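# Partial Regularity of Stationary Polyharmonic Maps of Arbitrary Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stationary critical points of $\int|\nabla^m u|^2dx$ among maps from an open subset of $\mathbb R^n$ into a closed manifold $\mathcal N\subset\mathbb R^L$, where $m\ge2$ and $n>2m$. We prove that every such map is smooth outside a closed set of vanishing $(n-2m)$-dimensional Hausdorff measure. This extends the theorems of Evans and Bethuel ($m=1$) and of Chang, Wang, and Yang and C. Wang ($m=2$) to all orders, dimensions, and targets.

Those theorems rest on monotonicity formulas, and we show that no formula of the customary kind exists if $m\geq3$ and $n$ is large. For instance, tangent maps of stationary triharmonic maps are always homogeneous if and only if $n\le30$. For $n=31$ the circle-valued map $|x|^{i\xi}$, where $\xi^4-95\xi^2+2088=0$, minimizes the energy. Both the counterexamples and our substitute for monotonicity come from the behavior of the indicial polynomials of $(-\Delta)^m$ on a vertical line.

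## 1. Introduction

Let $\Omega\subseteq\mathbb R^n$ be open and let $\mathcal N\subset\mathbb R^L$ be a smooth compact submanifold without boundary. Critical points of

$$E(u)=\int_\Omega|\n\!abla^mu|^2\,dx,\qquad u\in W^{m,2}(\Omega;\mathcal N),\tag{1.1}$$

are called (extrinsic) polyharmonic maps. They are basic examples of solutions of elliptic systems with critical growth. For $n=2m$ they are smooth, see [He02] for $m=1$ and [GS09] for higher orders. For $n>2m$ singularities occur, and a weakly harmonic map can even be discontinuous everywhere [Ri95]. The natural question is then whether stationary maps are partially regular.

We recall the definitions. Let $\Pi(y)$ be the orthogonal projection onto $T_y\mathcal N$. The map $u$ is *weakly polyharmonic* if

$$\int\nabla^mu\cdot\nabla^m(\Pi(u)\phi)\,dx=0,\qquad\phi\in C_0^\infty(\Omega;\mathbb R^L).\tag{1.2}$$

By mollification, (1.2) extends to compactly supported $\phi\in W^{m,2}\cap L^\infty$. The map is *stationary* if, in addition,

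$$\frac{d}{d\tau}E\big(u\circ(\mathrm{id}+\tau X)\big)\Big|_{\tau=0}=0,\qquad X\in C_0^\infty(\Omega;\mathbb R^n).\tag{1.3}$$

Minimizers are stationary. Our principal result states that for all $m\ge2$, all $n>2m$, and every $\mathcal N$,

$$\begin{gathered}\textit{a stationary polyharmonic map is smooth outside}\\ \textit{a relatively closed set }\Sigma\subset\Omega\textit{ with }\mathcal H^{n-2m}(\Sigma)=0.\end{gathered}\tag{1.4}$$

For $m=1$, (1.4) is due to Evans [Ev91] for spheres and to Bethuel [Be93] in general. For $m=2$ it is due to Chang, Wang, and Yang [CWY99] for spheres and to Wang [Wa04] in general, see also [An06], [St08].

For $m\ge3$ we know only of partial results. Angelsberg and Pumberger [AP09] assumed additional integrability of $\nabla^m u$. Gastel [Ga16] treated minimizers under the condition $\pi_1(\mathcal N)=\dots=\pi_{2m-1}(\mathcal N)=0$. Blatt [Bl17] found a monotonicity formula for $m=3$ and $n\le20$. To our knowledge, (1.4) was open both for stationary maps into spheres and for minimizers into general targets.

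The obstacle has been the lack of a monotonicity formula for $r^{2m-n}\int_{B(x,r)}|\nabla^mu|^2$. This obstacle is genuine. We will find numbers $n_m$, with $n_2=\infty$, $n_3=31$, and $n_m<\infty$ for all $m\geq3$, such that

$$\textit{all tangent maps of all stationary maps are homogeneous if and only if }n<n_m.\tag{1.5}$$

Our starting point is the method of Gesztesy and Hunziker [GH24], see also [GHT23]. They decide essential self-adjointness of $(-\Delta)^m+c|x|^{-2m}$ by separating variables and determining when the indicial polynomials have roots, possibly nonreal, on a critical vertical line. We examine the same polynomials on the line that corresponds to bounded solutions. Nonreal roots there produce the counterexamples in (1.5). For $c=0$, however, the line contains just one root, and near it the dissipation of energy has the favorable sign. Hence the scaled energy can grow only where $(-\Delta)^mu$ fails to be scale invariant. We show that this happens on a very small set, and then eliminate the set by iteration.

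Section 2 contains the spectral analysis and proves (1.5) in Theorem 2.4. Section 3 estimates the set on which the scaled energy grows. Section 4 constructs a moving frame that tolerates an exceptional set. Statement (1.4) is Theorem 5.3. Appendix A proves an inequality for vector-valued $L^1$-functions.

Throughout, $m\ge2$, $d=n-2m\geq1$, and $B_r=B(0,r)$. Positive constants $c,C$ depend only on $m,n,\mathcal N$. We write $\|\cdot\|_{j,U}$ for the norm of $W^{j,2}(U)$, $\zeta_{x,r}(y)=\zeta((y-x)/r)$, and $[\nabla^m,\psi]f=\nabla^m(\psi f)-\psi\nabla^mf$. On balls $B$ of fixed radius we use the Gagliardo–Nirenberg inequalities

$$\begin{gathered}\|\nabla^jf\|_{L^{2m/j}}\le C\|f\|_{L^\infty}^{1-j/m}\|f\|_{m,B}^{j/m},\qquad \|f\|_{m,B}\le C(\|\nabla^mf\|_{L^2}+\|f\|_{L^1}),\\ \|f\|_{m-1,B}\le C\|f\|_{L^1}^{\gamma_0}\|f\|_{m,B}^{1-\gamma_0},\qquad\gamma_0=2/(n+2m).\end{gathered}\tag{1.6}$$

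## 2. Euler-Type Operators and a Substitute for the Monotonicity Formula

If $t=\ln|x|$ and $Y$ is a spherical harmonic of degree $\ell$, then

$$(-\Delta)^m(f(t)Y)=|x|^{-2m}(p_\ell(\partial_t)f)Y,\qquad p_\ell(z)=\prod_{j=0}^{m-1}(\ell+2j-z)(\ell+2j+d+z).\tag{2.1}$$

In the notation of [GH24], $p_\ell(z)=D_{m,n,\ell}(0;z+(n-1)/2)$. Define the even polynomial $q_\ell(\xi)=-\xi^{-1}\operatorname{Im}p_\ell(i\xi)$, $\xi\in\mathbb R$.

**Lemma 2.1.** (a) *There exist $\ell_0$ and a real $J\in C_0^\infty((-\ln2,\ln2))$ such that, for all $\ell$ and $\xi$,*

$$q_\ell(\xi)+C\,\mathbf 1_{\{\ell\le\ell_0\}}|\widehat J(\xi)p_\ell(i\xi)|^2\ge c(1+\ell^2+\xi^2)^{m-1}.\tag{2.2}$$

(b) *There is a threshold $n_m$ such that for $n<n_m$ the second term in (2.2) can be omitted, while for $n\ge n_m$ one has $p_0(i\xi)<0$ for some $\xi>0$. Moreover, $n_2=\infty$, $n_3=31$, and $n_m<\infty$ for $m\ge3$.*

*Proof.* (a) We have $p_\ell(i\xi)=\prod_j[(\ell+2j)(\ell+2j+d)+\xi^2-id\xi]$. Therefore $q_\ell(0)>0$ for every $\ell$, and
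$$q_\ell(\xi)=md(\ell^2+\xi^2)^{m-1}(1+o(1))\quad\text{as }\ell^2+\xi^2\to\infty.$$
Thus the set where $q_\ell(\xi)\le0$ is compact. It does not contain $(\ell,\xi)=(0,0)$, the only zero of $p_\ell(i\xi)$. Choose $J\ge0$ with support so small that $\widehat J\ne0$ on this set, and take $\ell_0$ and $C$ large.

(b) In the open first quadrant put
$$h(z)=\sum_{j=0}^{m-1}[\arg(z+2j)-\arg(z+2j+d)].$$
Then $p_\ell(i\xi)=|p_\ell(i\xi)|e^{-ih(\ell+i\xi)}$ for $\xi>0$. The function $h$ is positive, bounded, and harmonic, and it vanishes on the positive real axis and at infinity. Also $h(i\xi)\to\pi/2$ as $\xi\downarrow0$.

If $h^*=\sup_{\xi>0}h(i\xi)<\pi$, the maximum principle gives $0<h<\pi$, so all $q_\ell$ are positive. If $h^*\ge\pi$, then $h(i\xi)=\pi$ for some $\xi>0$. Now $h(i\xi)<m\pi/2$, while $h^*$ is nondecreasing in $d$ and tends to $m\pi/2$ as $d\to\infty$. This gives all assertions except the value of $n_3$. For $m=3$,

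$$q_0(\xi)=d\big[3\xi^4-(n^2-24n+68)\xi^2+8(n-2)(n-4)\big].\tag{2.3}$$

For $n=30$ this has no real zero, since $248^2<96\cdot28\cdot26$. For $n=31$ the bracket equals $3(\xi^4-95\xi^2+2088)$, whose zeros are real. ∎

From now on $u$ is stationary and $v=u/\varepsilon$, where $\varepsilon\in(0,1]$ is a normalizing parameter. Constants do not depend on $\varepsilon$. Fix a smooth, radially nonincreasing $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$, and set

$$e=|\nabla^mv|^2,\qquad\Theta(x,r)=r^{-d}\int\chi_{x,r}\,e,\qquad\psi^\sharp=d\psi+y\cdot\nabla\psi.$$

Given $(x,r)$, let $V$ be the function $v(x+r\,\cdot)$ minus its mean over $B_{16}$, and put

$$\Lambda(x,r)=\|V\|_{m,B_{16}}\|V\|_{m-1,B_{16}},\qquad D(x,r)=\|y\cdot\nabla V\|^2_{m-1,\{1/2<|y|<2\}}.$$

**Lemma 2.2.** *Let $w=y\cdot\nabla v$ and $\psi\in C_0^\infty(\Omega)$. Then*

$$-\int\psi^\sharp e=\mathcal Q_\psi(v):=-2\int\nabla^mv\cdot[\nabla^m,\psi]w.\tag{2.4}$$

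*Proof.* For smooth $v$, the inner variation with $X=\psi y$ equals

$$2\int\nabla^mv\cdot\nabla^m(\psi w)=-\int\psi^\sharp e-\mathcal Q_\psi(v),\tag{2.5}$$

because $\nabla^mw=(y\cdot\nabla+m)\nabla^mv$. The inner variation and the right side of (2.5) are both continuous quadratic forms on $W^{m,2}$. They therefore agree there, and (1.3) applies. ∎

If $\psi$ is radial and $|\nabla^j\psi|\le C|y|^{-d-j}$ for $1\le j\le m$, the integrand of $\mathcal Q_\psi(v)$ is supported in $\operatorname{supp}\nabla\psi$ and equals

$$-2m\frac{\psi'(|y|)}{|y|}\,|(y\cdot\nabla)\nabla^{m-1}v|^2+O\Big(|y|^{-d}|\nabla^mv|\sum_{j=1}^{m-1}|y|^{j-m}|\nabla^jv|\Big).\tag{2.6}$$

Translating $x$ to the origin and taking $\psi=r^{-d}\chi_{0,r}$ gives the crude bound

$$r\partial_r\Theta(x,r)\ge-C\|\nabla^mV\|_{L^2(B_2)}\sum_{j=1}^{m-1}\|\nabla^jV\|_{L^2(B_2)}.\tag{2.7}$$

To refine it, let $Y$ run through a real orthonormal basis of spherical harmonics. For the finitely many $Y$ of degree at most $\ell_0$, define

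$$\psi_Y(y)=|y|^{-d}J(-\ln|y|)Y(y/|y|),\qquad\alpha_Y(x,r)=r^{-d}\int\nabla^mv\cdot\nabla^m(\psi_Y^\sharp)_{x,r}\in\mathbb R^L.$$

**Proposition 2.3.** *Let $0<a<b$, $B(x,16b)\subseteq\Omega$, and $I=\{r:8a\le r\le b/4\}$. Then*

$$\Theta(x,a)-\Theta(x,b)+c\int_ID(x,r)\frac{dr}r\le C\Lambda(x,a)+C\Lambda(x,b)+C\sum_Y\int_I|\alpha_Y(x,r)|^2\frac{dr}r.\tag{2.8}$$

*If $n<n_m$, the last term can be omitted.*

*Proof.* Take $x=0$ and $\psi=\int_a^br^{-d}\chi_{0,r}\,dr/r$. By (2.4), $\Theta(0,b)-\Theta(0,a)=\mathcal Q_\psi(v)$. Here $\psi'\le0$, the gradient of $\psi$ is supported in $\{a\le|y|\le2b\}$, and (2.6) applies. If $b\le32a$, this proves (2.8).

Let $b>32a$. Choose a radial cutoff $0\le\beta\le1$, supported in $\{2a<|y|<b\}$ and equal to $1$ on $\{4a\le|y|\le b/2\}$, with $|\nabla^j\beta|\le C|y|^{-j}$. Put $\tilde v=\beta v+(1-\beta)v_\pm$. The constant $v_-$, used on the inner side, is the mean of $v$ over $B_{16a}$, and $v_+$ is its mean over $B_{16b}$.

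The integrands (2.6) for $v$ and $\tilde v$ differ only in the two end annuli. There the principal term for $\tilde v$ is $\beta^2$ times that for $v$, up to lower-order terms. Consequently,

$$\mathcal Q_\psi(v)\ge\mathcal Q_\psi(\tilde v)-C\Lambda(0,a)-C\Lambda(0,b).\tag{2.9}$$

On $\{2a\le|y|\le b\}$, the function $\psi$ differs by a constant from $c_0|y|^{-d}$, where $c_0=\int_0^\infty\chi(s)s^{d-1}ds$. Also $(|y|^{-d})^\sharp=0$. Let $\tilde v_Y(t)$ and $\tilde w_Y=\partial_t\tilde v_Y$ be the spherical harmonic coefficients of $\tilde v$ and $\tilde w=y\cdot\nabla\tilde v$. For smooth $\tilde v$, (2.5) and (2.1) give

$$\mathcal Q_\psi(\tilde v)=-2c_0\sum_Y\int p_\ell(\partial_t)\tilde v_Y\cdot\partial_t\tilde v_Y\,dt=2c_0\sum_Y\int q_\ell(\xi)\big|\widehat{\tilde w_Y}(\xi)\big|^2d\xi,\tag{2.10}$$

where the sums run over all $Y$. Indeed, the even part of $p_\ell$ yields total derivatives. These integrate to zero, since $p_0(0)=0$ and $\tilde v_Y$ has compact support for $\ell\ge1$. By density, the outer members of (2.10) agree for $\tilde v\in W^{m,2}_{\rm loc}$. Thus (2.2) implies

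$$\mathcal Q_\psi(\tilde v)\ge c\|\tilde w\|^2_{m-1,\mathbb R\times\mathbb S^{n-1}}-C\sum_{\deg Y\le\ell_0}\int|J*p_\ell(\partial_t)\tilde w_Y|^2dt.$$

The first term dominates $c\int_ID\,dr/r$. To identify the second, note that for $r=e^t$,
$$(J*p_\ell(\partial_t)v_Y)(t)=\langle(-\Delta)^mv,\,r^{-d}(\psi_Y)_{0,r}\rangle.$$
Differentiating in $t$ shows that $J*p_\ell(\partial_t)\tilde w_Y=-\alpha_Y(0,r)$ for $r\in I$. The remaining values of $t$ contribute at most $C\Lambda(0,a)+C\Lambda(0,b)$, as one sees by moving $p_\ell(\partial_t)$ onto $J$. Together with (2.9) this proves (2.8). The last assertion follows from Lemma 2.1(b). ∎

A *tangent map* of $u$ at $x$ is a weak $W^{m,2}_{\rm loc}(\mathbb R^n)$-limit of $u(x+r_i\,\cdot)$, where $r_i\downarrow0$.

**Theorem 2.4.** (a) *If $n<n_m$, a stationary map has tangent maps at every point, and they are all homogeneous of degree zero.*

(b) *If $n\ge n_m$, then for some $\xi>0$ the map $u(x)=|x|^{i\xi}$ from $B_1$ to $\mathbb S^1\subset\mathbb C$ is the unique minimizer of $E$ with its boundary values. None of its tangent maps at $0$ is homogeneous.*

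*Proof.* (a) Take $\varepsilon=1$ and fix $b$. Since $u$ is bounded, (1.6) gives $C\Lambda(x,a)\le\frac12\Theta(x,16a)+C'$. Then (2.8) and iteration show that $\Theta(x,a)$ stays bounded as $a\downarrow0$. So tangent maps exist, and (2.8) yields
$$\int_{B(x,b/8)}|(y-x)\cdot\nabla u|^2|y-x|^{-n}dy<\infty.$$
This integral is scale invariant, hence every tangent map has vanishing radial derivative.

(b) Choose $\xi$ with $p_0(i\xi)=-c_1<0$. Then $((-\Delta)^m+c_1|x|^{-2m})u=0$, and this holds weakly across the origin because $n>2m$. If $f\in W_0^{m,2}(B_1)$ and $|u+f|=1$, then $2u\cdot f=-|f|^2$. As in the argument for the equator map in [JK83], it follows that
$$E(u+f)-E(u)=\int\big(|\nabla^mf|^2+c_1|x|^{-2m}|f|^2\big)dx.$$
The tangent maps at $0$ are the maps $e^{i\vartheta}|x|^{i\xi}$, $\vartheta\in\mathbb R$. ∎

**Remark 2.5.** The minimizer in (b) is invariant under dilation by $e^{2\pi/\xi}$. It therefore rules out every scale-covariant monotone quantity that is constant only on homogeneous maps. The dimensions $7\le n\le20$ of [Bl17] are those in which all coefficients in (2.3) are nonnegative. ⋄

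## 3. The Set on Which the Scaled Energy Grows

Put $H=\sum_{j=1}^m|\nabla^ju|^{1/j}$ and $H_-=\sum_{j=1}^{m-1}|\nabla^ju|^{1/j}$. Abbreviate $\Pi=\Pi(u)$ and $\Pi^\perp=\mathrm{Id}-\Pi$. Since $\Pi^\perp\nabla u=0$,

$$\Pi^\perp\nabla^mu=-[\nabla^{m-1},\Pi^\perp]\nabla u.\tag{3.1}$$

By (1.2), $\int\nabla^mu\cdot\nabla^m\phi=\int\nabla^mu\cdot\nabla^m(\Pi^\perp\phi)$. Expand the right side, insert (3.1) in the term containing $\nabla^m\phi$, and integrate that term by parts once. The result is

$$\int\nabla^mv\cdot\nabla^m\phi=\sum_{j=0}^{m-1}\int N_j\cdot\nabla^j\phi,\tag{3.2}$$

where

$$|N_0|\le C\varepsilon^{-1}H^{2m},\qquad|N_j|\le C\varepsilon^{-1}H^{2m-j-1}H_-,\quad1\le j\le m-1.\tag{3.3}$$

Let $\operatorname{osc}(x,r)$ denote the mean of $|v-\bar v|$ over $B(x,r)$, where $\bar v$ is the mean of $v$ over this ball. Given $\eta\in(0,1]$, set

$$\lambda=\eta^{\gamma_0/m^2},\qquad\kappa=\lambda^{1/(2m+2)}=\eta^\gamma.\tag{3.4}$$

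This defines $\gamma=\gamma(m,n)>0$. We call $(x,r)$ *tame* if

$$B(x,16r)\subseteq\Omega,\qquad\int_{B(x,16r)}e\le(16r)^d,\qquad\operatorname{osc}(x,16r)\le\eta.$$

**Lemma 3.1.** *Let $(x,r)$ be tame. Then*

$$\Lambda(x,r)\le C\lambda,\qquad\int_{B(x,16r)}H^{2m}\le C\varepsilon^2r^d,\tag{3.5}$$

$$\Big|r^{-d}\int\zeta_{x,r}N_0\Big|\le C\lambda\|\zeta\|_{C^{2m}},\qquad\zeta\in C_0^\infty(B_{16}).\tag{3.6}$$

*With $G_r=\varepsilon^{-2}H^{2m}\min(rH,(rH)^{-1})$, one also has*

$$\mathcal R(x,r)^2\le C\kappa^2r^{-d}\int_{B(x,2r)}G_r,\qquad\mathcal R(x,r):=\sum_{j=1}^{m-1}r^{-d-j}\int_{B(x,2r)}|N_j|.\tag{3.7}$$

*Proof.* Rescale so that $(x,r)=(0,1)$. By (1.6), $\|V\|_{m,B_{16}}\le C$ and $\|V\|_{m-1,B_{16}}\le C\eta^{\gamma_0}$. These bounds, and (1.6) applied to the bounded function $\varepsilon V$, give (3.5).

Next, $\|H_-\|_{L^2(B_{16})}\le C\eta^{\gamma_0/(m-1)}$. Interpolation with $L^{2m}$ yields $\|H_-\|_{L^m(B_{16})}\le C\lambda$. For $1\le j\le m-1$ we have $2m-j-1\ge m$, so Hölder's inequality gives

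$$\int_{B_{16}}|N_j|\le C\varepsilon^{-1}\|H\|_{L^{2m}}^{2m-j-1}\|H_-\|_{L^m}\le C\lambda.\tag{3.8}$$

Since $|\int\nabla^mv\cdot\nabla^m\zeta|\le C\eta\|\zeta\|_{C^{2m}}$, (3.6) follows from (3.2).

Finally, let $I_0=\varepsilon^2\int_{B_2}G_1\le C$ and $p=(2m+1)/(m+1)<2$. Then
$$\varepsilon\mathcal R\le C\int_{B_2\cap\{H>1\}}H^{2m-1}+C\int_{B_2\cap\{H\le1\}}H^{m+1}\le CI_0^{1/p}.$$
Hence $\mathcal R^p\le C\int_{B_2}G_1$. Multiplying by $\mathcal R^{2-p}\le C\lambda^{1/(m+1)}=C\kappa^2$ proves (3.7). ∎

A triple $(x,a,b)$ with $0<a<b$ is called a *crossing* if $(x,r)$ is tame and $\Theta(x,r)\ge1/2$ for all $r\in[a,b]$, and if $\Theta(x,a)\ge\Theta(x,b)+\kappa$.

**Proposition 3.2.** *There is $\bar\eta=\bar\eta(m,n,\mathcal N)>0$ with the following property. Let $\eta\le\bar\eta$, and let $(x_i,a_i,b_i)$ be finitely many crossings. Suppose that the balls $B(x_i,2a_i)$ are disjoint and that all $B(x_i,16b_i)$ lie in an open set $O\Subset\Omega$. Then*

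$$\sum_ia_i^d\le C\kappa\,\varepsilon^{-2}\int_OH^{2m}.\tag{3.9}$$

*Proof.* The idea is that on most scales $N_0$ is nearly a small constant multiple of $e$, and that (2.4) controls the scale dependence of $e$.

Apply Lemma A.1 to $U=\mathbf 1_O\,(N_0,\lambda e)$. It provides smooth kernels $k_r$ and functions $\Gamma_r\geq0$ such that

$$\int_0^\infty\!\!\int(\Gamma_r+\mathbf 1_OG_r)\,dy\,\frac{dr}r\le C\varepsilon^{-2}\int_OH^{2m}.\tag{3.10}$$

Let $(x,a,b)$ be one of the crossings, $r\in[a,b]$, and $y\in B(x,r/2)$. For $\deg Y\le\ell_0$, write
$$z=(z',\lambda z'')=r^{-d}\int(\psi_Y^\sharp)_{x,r}U,\qquad\bar U=(\bar N,\lambda\bar e)=r^{2m}(k_r*U)(y).$$
Tameness and (3.6) give $|z|+|\bar U|\le C\lambda$, while $\Theta(x,r)\ge1/2$ gives $\bar e\ge c$.

Let $Q$ be the orthogonal projection onto $\bar U^\perp$. Then
$$|Qz|^2\le C\lambda r^{2m}\Gamma_r(y).$$
This follows from (A.1) if $r^{2m}\Gamma_r(y)\le\lambda$, and from $|z|\le C\lambda$ otherwise.

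The linear map $(z',\lambda z'')\mapsto z'-(\bar N/\bar e)z''$ annihilates $\bar U$ and has norm at most $C$. Therefore $|z'|\le C|Qz|+C\lambda|z''|$. Moreover, $|z''|^2\le CD(x,r)$ by (2.4), and $|\alpha_Y(x,r)-z'|\le C\mathcal R(x,r)$ by (3.2). Averaging over $y$ and using (3.7), we find

$$|\alpha_Y(x,r)|^2\le C\lambda^2D(x,r)+C\kappa^2r^{-d}\int_{B(x,2r)}(\Gamma_r+G_r).$$

Insert this into (2.8). For small $\bar\eta$, the term $C\lambda^2D$ is absorbed on the left, and the boundary terms are at most $C\lambda\le\kappa/2$. Hence

$$1\le C\kappa\int_{a_i}^{b_i}r^{-d}\int_{B(x_i,2r)}(\Gamma_r+G_r)\,dy\,\frac{dr}r\qquad\text{for each }i.\tag{3.11}$$

Fix $(y,r)$ and consider the indices with $a_i\le r\le b_i$ and $|x_i-y|<2r$. For them, $a_i^d\le2\int_{B(x_i,2a_i)}e$, and these disjoint balls lie in $B(y,4r)$. Tameness of any one such $(x_i,r)$ shows that the sum of these $a_i^d$ is at most $Cr^d$. Multiply (3.11) by $a_i^d$, sum over $i$, and use (3.10). ∎

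## 4. A Moving Frame in the Presence of an Exceptional Set

Moving frames entered this subject through Hélein [He02], and the role of antisymmetry was identified by Rivière [Ri07]. We obtain a frame by parallel transport from coarse to fine scales, an idea taken from Tao's gauges for wave maps [Ta04]. We estimate it pointwise by Hedberg's splitting argument [Hd72]. This section does not use (1.3).

**Proposition 4.1.** *Let $u$ be weakly polyharmonic in $B_2$ with $\|\nabla^mu\|_{L^2(B_2)}\le1$. Let $0<\delta\le1$ and let $\mathcal B\subseteq B_1$ be measurable. Suppose that the mean oscillation of $u$ on $B(x,r)$ is at most $\delta$ whenever $x\in B_1\setminus\mathcal B$ and $r\le1$. Put $\mu=\int_{\mathcal B}(1+|\nabla^mu|^2)$. Then, for $\phi\in C_0^\infty(B_1;\mathbb R^L)$,*

$$\Big|\int\nabla^mu\cdot\nabla^m\phi\Big|\le C\big(\delta\|\nabla^mu\|_{L^2(B_2)}+\delta^2+\mu^{1/2}\big)\|\phi\|_{C^{m+1}}.\tag{4.1}$$

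*Proof.* Let $u_s$, $0<s\le1$, be the mollification of $u$ at scale $s$ by a kernel in $C_0^\infty(B_1)$ that reproduces polynomials of degree less than $m$. Let $g_0$ be the maximal function of $\mathbf 1_{B_2}|\nabla^mu|$. At a point $x\notin\mathcal B$ with $g_0(x)<\infty$, put
$$g=g_0+\delta,\qquad\rho=(\delta/g)^{1/m}\le1,\qquad\bar s=\max(s,\rho).$$
The oscillation bound and Poincaré's inequality give $|\partial_s\nabla^ju_s|\le Cs^{-j-1}\min(\delta,s^mg)$. Also $|\nabla^ju_s|\le C\delta s^{-j}$ for $j\ge1$, and $|\nabla^mu_s|\le Cg$. Integrating the first bound from $s$ to $\rho$ when $s<\rho$, we obtain

$$|\nabla^ju_s|+|\partial_s\nabla^{j-1}u_s|\le C\delta\bar s^{-j},\qquad1\le j\le m.\tag{4.2}$$

Extend $\Pi$ to a smooth, compactly supported, symmetric matrix function on $\mathbb R^L$. The one-form $\omega=(\mathrm d\Pi)\Pi-\Pi\,\mathrm d\Pi$ has antisymmetric values. Define orthogonal matrices $P_s(x)$ and a connection $A_s$ by
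$$\partial_sP_s=\omega(u_s)[\partial_su_s]P_s,\quad P_1=\mathrm{Id},\qquad\nabla P_s=\omega(u_s)[\nabla u_s]P_s+P_sA_s.$$
Differentiation gives
$$A_1=-\omega(u_1)[\nabla u_1],\qquad\partial_sA_s=P_s^{T}F(u_s)[\partial_su_s,\nabla u_s]P_s,$$
where the curvature $F$ is a fixed smooth two-form with compact support. By induction on $j=1,\dots,m$,

$$|\nabla^{j-1}A_s|\le C\delta+C\delta^2\bar s^{-j},\qquad|\nabla^jP_s|\le C\delta\bar s^{-j}.\tag{4.3}$$

Indeed, (4.2) and the bounds for $\nabla^iP_s$, $i<j$, give $|\partial_s\nabla^{j-1}A_s|\le C\delta^2\bar s^{-j-1}$. Integration in $s$ yields the first estimate, and the formula for $\nabla P_s$ then yields the second. Likewise $|P_s-\mathrm{Id}|\le C\delta/\rho$.

The same estimates hold at almost every point of $B_1$ if $\delta$ is replaced by $1+\operatorname{diam}\mathcal N$, in which case $\rho^{-m}\le1+g_0\in L^2$. So along a sequence $s\downarrow0$, $P_s$ converges weakly in $W^{m,2}(B_1)$ to an orthogonal $P$, and $A_s$ converges weakly in $W^{m-1,2}(B_1)$ to some $A$. The pointwise bounds persist with $\bar s=\rho$, and $\nabla P=\omega(u)[\nabla u]P+PA$.

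Let $Z=\Pi P$. Since $\Pi(\nabla\Pi)\Pi=0$ along $u$,
$$\nabla Z=\Pi^\perp(\nabla\Pi)P+\Pi PA.$$
Thus, off $\mathcal B$ and for $1\le j\le m$,

$$\nabla^jZ=\Pi^\perp(\nabla^j\Pi)P+O(\delta+\delta^2\rho^{-j}),\qquad|\Pi^\perp\nabla^mu|\le C\delta^2\rho^{-m},\tag{4.4}$$

the last bound coming from (3.1). Testing (1.2) with $P\phi$ gives
$$\int\nabla^mu\cdot\nabla^m\phi=\int\nabla^mu\cdot(\mathrm{Id}-P)\nabla^m\phi+\int\Pi^\perp\nabla^mu\cdot P\nabla^m\phi-\int\nabla^mu\cdot[\nabla^m,Z]\phi.$$

In the first integral on the right, move one derivative off $u$. Normalize $\|\phi\|_{C^{m+1}}=1$. By (4.2)–(4.4), off $\mathcal B$ each of the three integrands is bounded by
$$C(\delta^2\rho^{-m}+\delta^3\rho^{-2m})=C\delta(g+g^2).$$
On $\mathcal B$ each is bounded by $C(1+|\nabla^mu|)(1+g_0)$. The maximal inequality and Cauchy–Schwarz now give (4.1). ∎

## 5. Partial Regularity in All Orders and Dimensions

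**Lemma 5.1.** *There are $\theta,\delta_0\in(0,1/4)$ such that $\operatorname{osc}(0,\theta)\le\eta/2$ whenever $\eta>0$, $\operatorname{osc}(0,1)\le\eta$, and*

$$\Big|\int\nabla^mv\cdot\nabla^m\phi\Big|\le\delta_0\eta\|\phi\|_{C^{m+1}},\qquad\phi\in C_0^\infty(B_1;\mathbb R^L).\tag{5.1}$$

*Proof.* Let $f\in C_0^\infty(B_\theta;\mathbb R^L)$ have mean zero, with $|f|\le1$. Let $\Phi$ be the fundamental solution of $(-\Delta)^m$, and put $\phi=\beta\,(\Phi*f)$, where $\beta\in C_0^\infty(B_1)$ equals $1$ on $B_{1/2}$. Since $m+1\le2m-1$, we have $\|\phi\|_{C^{m+1}}\le C$. Since $f$ has mean zero, $|(-\Delta)^m\phi-f|\le C\theta^{n+1}$. Hence $|\int v\cdot f|\le C(\delta_0+\theta^{n+1})\eta$. By duality, $\operatorname{osc}(0,\theta)\le C(\delta_0\theta^{-n}+\theta)\eta$. Choose first $\theta$ and then $\delta_0$. ∎

Put $M=40/\theta$, and define the boxes
$$\mathcal X_k(x,r)=\{(y,s):|y-x|\le M^kr,\ r\le s\le M^kr\}.$$

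**Proposition 5.2.** *There is $\varepsilon=\varepsilon(m,n,\mathcal N)\in(0,1]$ such that, for every integer $k\ge0$, if $B(x,4M^kr)\subseteq\Omega$ and $\Theta\le1/2$ on $\mathcal X_k(x,r)$, then*

$$\operatorname{osc}(x,r)\le\eta_k:=2^{-k}\varepsilon^{-1}(1+\operatorname{diam}\mathcal N).\tag{5.2}$$

*Proof.* We use decreasing levels in the manner of De Giorgi. Call $\eta_k$ *small* if $\eta_k\le\varepsilon^{1/(2m)}$. In that case $2^k\le C\eta_k^{-2m-1}$. We can therefore fix an integer $K$, independent of $\varepsilon$, such that

$$M^{2nk}\eta_k^{\gamma K}\le C\eta_k^{4m+4}\quad\text{whenever }\eta_k\text{ is small}.\tag{5.3}$$

Let $\tau_0=1$. Put $\tau_{k+1}=\tau_k-K\eta_k^\gamma$ if $\eta_k$ is small, and $\tau_{k+1}=\tau_k$ otherwise. The total decrease is at most $CK\varepsilon^{\gamma/(2m)}$, so all $\tau_k\ge1/2$ if $\varepsilon$ is small. We prove by induction on $k$ the stronger assertion $(\mathrm A_k)$ in which $\Theta\le1/2$ is replaced by $\Theta\le\tau_k$. Assertion $(\mathrm A_0)$ is trivial.

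Assume $(\mathrm A_k)$, and write $\eta=\eta_k$ and $R=M^k$. In proving $(\mathrm A_{k+1})$ we may rescale so that $(x,r)=(0,\theta)$. Then $B_{160R}\subseteq\Omega$, and

$$\Theta(y,s)\le\tau_{k+1}\quad\text{for }|y|\le40R,\ 1\le s\le40R.\tag{5.4}$$

By $(\mathrm A_k)$, $\operatorname{osc}(0,1)\le\eta$. By Lemma 5.1 it remains to verify (5.1).

*Step 1: the case where $\eta$ is not small.* Since $\int_{B_1}e\le1$, (5.1) follows from Cauchy–Schwarz if $\eta\ge C/\delta_0$. If $\varepsilon^{1/(2m)}<\eta<C/\delta_0$, then (1.6) gives $\int_{B_1}H^{2m}\le C\varepsilon^2$. By (3.3),
$$\sum_j\int_{B_1}|N_j|\le C\varepsilon^{1/m}\le C\varepsilon^{1/(2m)}\eta,$$
which gives (5.1) for small $\varepsilon$. From now on $\eta$ is small. We use the notation (3.4), so that $\tau_k=\tau_{k+1}+K\kappa$, and we may assume $\eta\le\bar\eta$.

*Step 2: stopping radii.* For $|y|\le40R$, put $\varrho_0(y)=1$ and
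$$\varrho_j(y)=\sup\{s\in(0,1]:\Theta(y,s)\ge\tau_{k+1}+j\kappa\},\qquad1\le j\le K,$$
with $\sup\emptyset=0$. Write $\varrho=\varrho_K$. Call $y$ *leading* if $\varrho(y)>0$ and there is no $y'$ with
$$\varrho(y')\ge16\varrho(y),\qquad|y'-y|\le R\varrho(y').$$
Let $S$ be the set of leading points with $|y|\le3R$. We claim that

$$(y,r)\text{ is tame for all }y\in S\text{ and }\varrho(y)\le r\le2.\tag{5.5}$$

Indeed, suppose $\Theta(y',s)>\tau_k$ at some $(y',s)\in\mathcal X_k(y,16r)$. By (5.4), $s<1$. Thus $\varrho(y')\ge16r\ge16\varrho(y)$ and $|y'-y|\le16Rr\le R\varrho(y')$, which is excluded. So $(\mathrm A_k)$ applies at $(y,16r)$, and (5.5) follows.

Now let
$$\mathcal B=\{x\in B_1:\operatorname{osc}(x,r)>\eta\text{ for some }r\le1\}.$$
If $x\in\mathcal B$, then $(\mathrm A_k)$ provides $y$ with $\varrho(y)>0$ and $|x-y|\le R\varrho(y)$. If $y$ is not leading, pass to a point $y'$ as in the definition, and repeat. The radii grow by a factor of at least $16$ and never exceed $1$, so the process stops. Summing the distances gives

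$$\mathcal B\subseteq\bigcup_{y\in S}B(y,2R\varrho(y)).\tag{5.6}$$

*Step 3: a John–Nirenberg type iteration.* Let $\sigma_j$ be the supremum of $\sum_i\varrho_j(y_i)^d$ over finite families $y_i\in S$ for which the balls $B(y_i,2\varrho_j(y_i))$ are disjoint. Clearly $\sigma_0\le CR^n$. We show that

$$\sigma_j\le C\kappa\,\sigma_{j-1},\qquad1\le j\le K.\tag{5.7}$$

Take a family admissible for $\sigma_j$. Put $a_i=\varrho_j(y_i)$, and let $b_i$ be the first radius above $a_i$ at which $\Theta(y_i,\cdot)=\tau_{k+1}+(j-1)\kappa$. Then $b_i\le\varrho_{j-1}(y_i)$, and $(y_i,a_i,b_i)$ is a crossing by (5.5).

By Vitali's lemma, choose a disjoint subfamily $B(y_l,2s_l)$, $s_l=\varrho_{j-1}(y_l)$, of the balls $B(y_i,2\varrho_{j-1}(y_i))$. Each $i$ is assigned to some $l$ with $\varrho_{j-1}(y_i)\le s_l$ and $|y_i-y_l|\le4s_l$. Apply Proposition 3.2 to the indices assigned to $l$, with $O=B(y_l,32s_l)$. Since $(y_l,2s_l)$ is tame, (3.5) shows that their contribution is at most $C\kappa s_l^d$. Summing over $l$ proves (5.7).

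*Step 4: conclusion.* By (5.6) and Vitali's lemma, $\mathcal B$ is covered by balls $B(y_i,10R\varrho(y_i))$ with
$$\sum_i\varrho(y_i)^d\le\sigma_K\le CR^n\kappa^K.$$
Moreover, $\Theta(y_i,10R\varrho(y_i))\le1$. Using (5.3), we get
$$\mu=\int_{\mathcal B}(1+|\nabla^mu|^2)\le CR^{2n}\kappa^K\le C\eta^{4m+4}\le C\varepsilon^2\eta^4.$$
Apply Proposition 4.1 with $\delta=\varepsilon\eta$, noting that $\|\nabla^mu\|_{L^2(B_2)}\le C\varepsilon$. After division by $\varepsilon$,
$$\Big|\int\nabla^mv\cdot\nabla^m\phi\Big|\le C(\varepsilon+\eta)\,\eta\,\|\phi\|_{C^{m+1}}.$$
Since $\eta\le\varepsilon^{1/(2m)}$, this implies (5.1) for small $\varepsilon$. None of the restrictions on $\varepsilon$ depends on $k$. ∎

**Theorem 5.3.** *Let $m\ge2$, $n>2m$, and let $\mathcal N\subset\mathbb R^L$ be a smooth compact submanifold without boundary. There is $\varepsilon_0=\varepsilon_0(m,n,\mathcal N)>0$ such that a stationary polyharmonic map $u\in W^{m,2}(\Omega;\mathcal N)$ is smooth in $B(x_0,r_0/2)$ whenever $B(x_0,r_0)\subseteq\Omega$ and*

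$$r_0^{2m-n}\int_{B(x_0,r_0)}|\nabla^mu|^2\le\varepsilon_0.\tag{5.8}$$

*In particular, $u$ is smooth outside a relatively closed set $\Sigma$ with $\mathcal H^{n-2m}(\Sigma)=0$.*

*Proof.* Take $B(x_0,r_0)=B_1$, and fix $\varepsilon$ as in Proposition 5.2. Let $s_0=10^{-4}$ and
$$\mathcal S=\{(y,s):0<s\le s_0,\ |y|\le\tfrac12+10\sqrt s\,\}.$$
We claim that $\Theta<1/2$ on $\mathcal S$ if $\varepsilon_0$ is small.

Otherwise, choose $(x,s_*)\in\mathcal S$ with $\Theta(x,s_*)\ge1/2$ and $s_*$ maximal. By (5.8), $s_*^d\le2\varepsilon_0/\varepsilon^2$. For $2s_*\le r\le s_0^2$, let $k$ be the largest integer with $M^k\le r^{-1/2}$. Since $10\sqrt{s_*}+\sqrt r\le10\sqrt r$, the box $\mathcal X_k(x,r)$ lies in $\mathcal S\cap\{s>s_*\}$. Proposition 5.2 gives

$$\operatorname{osc}(x,r)\le Cr^{\gamma_1},\qquad\gamma_1=1/(2\log_2M).\tag{5.9}$$

By (2.7) and (1.6), it follows that $r\partial_r\Theta(x,r)\ge-Cr^{\gamma_0\gamma_1}$ for $s_*\le r\le s_0^2/2$. Hence, for $s_*\le r_1\le s_0^2/2$,
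$$\tfrac12\le\Theta(x,s_*)\le\varepsilon^{-2}r_1^{-d}\varepsilon_0+Cr_1^{\gamma_0\gamma_1}.$$
Choosing first $r_1$ and then $\varepsilon_0$ small produces a contradiction. This proves the claim.

Consequently (5.9) holds for all $x\in B_{1/2}$ and $r\le s_0^2$. By Campanato's criterion, $u$ is Hölder continuous in $B_{1/2}$. Gastel and Scheven [GS09] proved that Hölder continuous weakly polyharmonic maps are smooth in every dimension $n\ge2m$. This gives the first assertion.

The singular set is relatively closed, and it is contained in
$$\Big\{x:\limsup_{r\downarrow0}r^{-d}\int_{B(x,r)}|\nabla^mu|^2>0\Big\}.$$
This set is $\mathcal H^d$-null because $|\nabla^mu|^2\in L^1$ and $d<n$, see [EG92, Sect. 2.4.3]. ∎

**Remark 5.4.** Since minimizers are stationary, Theorem 5.3 removes the topological hypothesis from [Ga16]. It needs neither the additional integrability of [AP09] nor the dimension restriction of [Bl17], and smallness in (5.8) is required at one scale only. We have not treated intrinsic polyharmonic maps or boundary regularity. ⋄

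## Appendix A. An Excess Inequality for Vector-Valued Functions

Let $\nu_r=|B_{6r}|^{-1}\mathbf 1_{B_{6r}}$, and put
$$k_{r,j}=\nu_r*\nu_{r/4}*\dots*\nu_{4^{1-j}r},\qquad k_r=\lim_{j\to\infty}k_{r,j}.$$
These probability densities are supported in $\overline{B_{8r}}$ and equal $|B_{6r}|^{-1}$ on $B_{4r}$. They satisfy $k_r=k_{r,j}*k_{4^{-j}r}$. The Fourier transform of $k_1$ decays faster than any power, so $k_r=r^{-n}k_1(\cdot/r)$ is smooth. The next lemma is a multiscale form of De Giorgi's notion of excess.

**Lemma A.1.** *Let $U\in L^1(\mathbb R^n;\mathbb R^{L+1})$ and $U_r=k_r*U$. There are functions $\Gamma_r\ge0$ with*
$$\int_0^\infty\!\!\int\Gamma_r\,dy\,\frac{dr}r\le C\|U\|_{L^1}$$
*and the following property. Suppose $|y-x|<r/2$ and $U_r(y)\ne0$, and let $Q$ be the orthogonal projection onto $U_r(y)^\perp$. Then, for $\zeta\in C_0^1(B_2)$,*

$$\Big|Q\,r^{-n}\!\int\zeta_{x,r}U\Big|\le C\|\zeta\|_{C^1}\Big(\sqrt{|U_r(y)|\,\Gamma_r(y)}+\Gamma_r(y)\Big).\tag{A.1}$$

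*Proof.* Define
$$\Gamma_{r,j}=k_{r,j}*|U_{4^{-j}r}|-|U_r|\ge0,\qquad\Gamma_r=\sum_{j\ge1}4^{-j}\Gamma_{r,j}.$$
Then $\int\Gamma_{r,j}\,dy=\|U_{4^{-j}r}\|_{L^1}-\|U_r\|_{L^1}$. Integration against $dr/r$ telescopes and gives at most $j\ln4\,\|U\|_{L^1}$. This proves the integral bound.

Let $\mathbf n=U_r(y)/|U_r(y)|$. Every vector $z$ satisfies $|Qz|^2\le2|z|(|z|-\mathbf n\cdot z)$. By Cauchy–Schwarz, at the point $y$,

$$\big(k_{r,j}*|QU_{4^{-j}r}|\big)^2\le2\big(|U_r|+\Gamma_{r,j}\big)\Gamma_{r,j}.\tag{A.2}$$

Since $U_s=\nu_s*U_{s/4}$ and $U_s\to U$ in $L^1$ as $s\downarrow0$,
$$\int\zeta_{x,r}U=\int\zeta_{x,r}U_{r/4}+\sum_{j\ge2}\int\big(\zeta_{x,r}-\nu_{4^{1-j}r}*\zeta_{x,r}\big)U_{4^{-j}r}.$$
For each $j\ge1$, the factor multiplying $U_{4^{-j}r}$ is supported in $B(y,4r)$ and bounded by $C4^{-j}\|\zeta\|_{C^1}$. The left side of (A.1) is therefore at most
$$C\|\zeta\|_{C^1}\sum_{j\ge1}4^{-j}\big(k_{r,j}*|QU_{4^{-j}r}|\big)(y).$$
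Now apply (A.2) and Cauchy–Schwarz in $j$. ∎
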